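\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand\dC{\mathbb{C}}
\newcommand\dR{\mathbb{R}}
\newcommand\dN{\mathbb{N}}
\newcommand\dZ{\mathbb{Z}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cU{\mathcal{U}}
\newcommand\bs{\mathbf{s}}
\newcommand\bw{\mathbf{w}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Exponential polynomials with oscillating wandering domains and super-polynomial emergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
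\maketitle

\begin{abstract}
\noindent We exhibit finite-dimensional families of exponential polynomials with bounded singular set in which the functions with an oscillating wandering domain are dense in a non-empty open set. The emergence of the functions that we construct grows faster than any polynomial. With local density as the notion of typicality, this answers a question of Ledrappier.
\end{abstract}

\section{Introduction and results}

A transcendental entire function $f$ divides the plane into the \textit{Fatou set} $F(f)$, which is the largest open set on which the iterates $f^n$ are normal, and the \textit{Julia set} $J(f)=\dC\setminus F(f)$. We refer to \cite{bergweiler} for the basic theory. A component $U$ of $F(f)$ is a \textit{wandering domain} if the sets $f^n(U)$ lie in pairwise distinct components. It is \textit{oscillating} if the orbits of its points are unbounded but have bounded subsequences. The \textit{Eremenko--Lyubich class} $\cB$ consists of the transcendental entire functions whose critical and finite asymptotic values form a bounded set.\\

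Sullivan \cite{sullivan} proved that rational functions have no wandering domains. Eremenko and Lyubich \cite{el92} and Goldberg and Keen \cite{goldberg-keen} extended this to entire functions with finitely many singular values. The first entire function with a wandering domain is due to Baker \cite{baker}, and there are elementary examples such as $z+2\pi+\sin z$. In these examples the wandering domain tends to infinity, which cannot happen in the class $\cB$ by \cite{el92}. Oscillating wandering domains were first obtained by Eremenko and Lyubich \cite{el87}, who used approximation theory.

Whether a function in $\cB$ can have a wandering domain remained open until Bishop \cite{bishop} constructed one by quasiconformal folding; see also \cite{fjl}. Mart\'i-Pete and Shishikura \cite{mps} obtained examples of finite order by quasiconformal surgery. Mihaljevi\'c-Brandt and Rempe-Gillen \cite{mbrg} excluded wandering domains for many real functions in $\cB$, including some elementary ones with infinitely many singular values. To our knowledge, it has not been known whether an elementary function in $\cB$ can have a wandering domain, nor whether any elementary entire function can have an oscillating one.\\

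A second question concerns the statistics of orbits. The \textit{empirical measures} of a point $z$ are
$$\mu_n^z:=\frac1n\sum_{k=0}^{n-1}\delta_{f^k(z)}.$$
We regard them as measures on the Riemann sphere, which carries the spherical metric and the normalized spherical area. The \textit{Wasserstein distance} $d_W(\mu,\mu')$ is the supremum of $\int\varphi\,d(\mu-\mu')$ over all real $1$-Lipschitz functions $\varphi$. Following Berger \cite{berger}, the \textit{emergence} $\cE_f(\varepsilon)$ is the least number $L$ of probability measures $\mu_1,\dots,\mu_L$ such that
\begin{equation}\label{eq_emergence}
\limsup_{n\to\infty}\int\min_{1\le l\le L}d_W(\mu_n^z,\mu_l)\,d\area(z)<\varepsilon.
\end{equation}
It is called \textit{super-polynomial} if it is not bounded by a power of $1/\varepsilon$ as $\varepsilon\to0$. Berger conjectured that this behaviour is typical in many categories of dynamical systems.

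Berger and Biebler \cite{berger-biebler} confirmed the conjecture for real polynomial automorphisms of $\dC^2$, where ``typical'' means \textit{locally dense}, that is, dense in a non-empty open subset of a finite-dimensional family. In their examples the emergence comes from a wandering domain. In the introduction of their paper they record the question, raised by Ledrappier, whether there are typical transcendental maps of $\dC$ with super-polynomial emergence. They point out that this bears on whether the dynamics of such maps on the Fatou set is always simple. In the space of all entire functions, Runge's theorem leaves a great deal of freedom, so we consider the question in a finite-dimensional family, as in \cite{berger-biebler}.\\

We treat both questions by means of the exponential polynomials
$$f_a(z):=\sum_{k=1}^Na_k\exp(i\omega_kz^d),\qquad a=(a_1,\dots,a_N)\in(\dC^*)^N,$$
where $\dC^*=\dC\setminus\{0\}$. The integer $d\ge1$ and the real frequencies $\omega_1<\dots<\omega_N$ are fixed. We assume that $\omega_1<0<\omega_N$, and that there are $c>0$ and $\tau\in(0,N)$ with
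\begin{equation}\label{eq_dioph}
|n_1\omega_1+\dots+n_N\omega_N|\ge c|n|^{-\tau}\quad\text{for all }n\in\dZ^N\setminus\{0\}.
\end{equation}
Almost every $\omega\in\dR^N$ satisfies \eqref{eq_dioph}. We write $g_a(u):=\sum_ka_k\exp(i\omega_ku)$, so that $f_a(z)=g_a(z^d)$, and put
$$\cU:=\{a\in(\dC^*)^N:\ |v|>\dist(0,J(f_a))\text{ for some critical value }v\text{ of }g_a\}.$$
We will see that every $f_a$ belongs to $\cB$, that $\cU$ is open, and that for every $a\in(\dC^*)^N$ we have $\lambda a\in\cU$ if $|\lambda|$ is large.

\begin{thm}\label{thm_short}
Let $N\ge13$. Then the parameters $a$ for which $f_a$ has an oscillating wandering domain are dense in $\cU$.
\end{thm}

Some restriction on $a$ is needed. Indeed, if $a$ is fixed and $|\lambda|$ is small, then $f_{\lambda a}$ is hyperbolic and thus has no wandering domain. The following is a concrete case of the theorem.

\begin{example}\label{example}
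Let $\theta:=-2^{1/13}$ and
$$f(z):=\sum_{k=0}^{12}a_k\exp(i\theta^kz),$$
where $a_k\ne0$ for all $k$. Suppose that $f(0)=0$ and $|f'(0)|>1$. Then an arbitrarily small change of the coefficients yields a function of order $1$ in the class $\cB$ which has a wandering domain.
\end{example}

Theorem \ref{thm_short} is contained in the next result, which also answers Ledrappier's question.

\begin{thm}\label{thm_detailed}
Let $N\ge13$. For every $a$ in a dense subset of $\cU$, the function $f_a$ has an oscillating wandering domain $U$ and an invariant Cantor set $K\subset J(f_a)$ with the following properties.
\begin{enumerate}
\item[(a)] The restriction of $f_a$ to $K$ is conjugate to the one-sided shift on two symbols.
\item[(b)] For every $z\in U$, every invariant probability measure on $K$ is a limit point of the sequence $(\mu_n^z)$.
\item[(c)] There is $\alpha>0$ such that $\cE_{f_a}(\varepsilon)\ge\exp(\varepsilon^{-\alpha})$ for all small $\varepsilon>0$.
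\end{enumerate}
\end{thm}

The parameters are obtained as limits. We do not claim that they form a residual set or a set of positive measure, and we have no reason to think that the bound $N\ge13$ is sharp.\\

Exponential polynomials were also studied by Wolff \cite{wolff}. She showed that, away from a thin exceptional set, an exponential polynomial behaves like one of its summands. For the functions she considers, this gives strong expansion and injectivity on small disks, so that orbits can be prescribed by nested pull-backs. Her main result \cite[Theorem 1.3]{wolff} applies to $f_a$ if $d\ge3$, and says in particular that all points outside a set of finite Lebesgue measure lie in $J(f_a)$ and tend to infinity. So for $d\ge3$ the behaviour described in Theorem \ref{thm_detailed} takes place in a Fatou set of finite measure.

Wolff uses the dominant term to keep orbits out of the exceptional set. We use it to send them to prescribed points of that set, namely to critical points of large modulus. A passage near a critical point squares the size of a small disk, and this compensates for the expansion on the way to the next one. The critical values must then be placed with great precision, which amounts to infinitely many conditions on finitely many coefficients. We meet them with the scheme of Berger and Biebler \cite{berger-biebler}, which builds on work of Colli and Vargas \cite{colli-vargas}: the scales shrink doubly exponentially, and at each step only the most recent conditions are solved exactly. In \cite{berger-biebler}, approximate solutions are supplied by robust homoclinic tangencies. Here they come from the almost periodicity of $g_a$.

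From now on $N\ge13$, and $d$ and $\omega$ are as above. Section \ref{sec_f} derives inverse branches of $f_a$ from the dominant term. Section \ref{sec_crit} shows how the critical values can be moved. Theorem \ref{thm_detailed} is proved in Section \ref{sec_proof}, and Example \ref{example} is checked in Section \ref{sec_example}.

\section{The behaviour of $f_a$}\label{sec_f}

We write $D(z,r)$ for the open disk with centre $z$ and radius $r$. The symbols $\Log$ and $u^{1/d}$ denote principal branches. Since $\log\cos$ is concave on $(-\pi/2,\pi/2)$, we have
\begin{equation}\label{eq_root}
\re(u^{1/d})\ge(\re u)^{1/d}\quad\text{if }\re u>0.
\end{equation}
The letter $C$ denotes positive constants whose value may change.

The first lemma is the form that \cite[Lemma 2.3]{wolff} takes for our functions. In the variable $u=z^d$, the exceptional set is a horizontal strip.

\begin{lemma}\label{lemma_dominant}
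As $\im u\to+\infty$,
$$g_a(u)=(1+o(1))\,a_1e^{i\omega_1u}\quad\text{and}\quad g_a'(u)=(1+o(1))\,i\omega_1a_1e^{i\omega_1u},$$
uniformly in $\re u$ and locally uniformly in $a$. As $\im u\to-\infty$, the same holds with the index $N$ in place of $1$. Moreover, $f_a\in\cB$, and $J(f_a)$ meets every circle $\{|z|=r\}$ with $r>\dist(0,J(f_a))$.
\end{lemma}

\begin{proof}
The asymptotic formulas follow from $|e^{i\omega_ku}|=e^{-\omega_k\im u}$. They show that the zeros of $g_a'$ lie in a horizontal strip. As $g_a$ is bounded on this strip, the critical values of $f_a$ are bounded. The function $f_a$ has finite order, so it has finitely many asymptotic values by the Denjoy--Carleman--Ahlfors theorem. Thus $f_a\in\cB$. All Fatou components of a function in $\cB$ are simply connected \cite[Section 2]{el92}. Hence a circle contained in $F(f_a)$ bounds a disk contained in $F(f_a)$.
\end{proof}

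\begin{lemma}\label{lemma_U}
The set $\cU$ is open. For every $a\in(\dC^*)^N$, the function $g_a$ has a non-zero critical value, and $\lambda a\in\cU$ if $|\lambda|$ is sufficiently large.
\end{lemma}

\begin{proof}
Repelling periodic points are dense in the Julia set. Both they and the critical points persist under small perturbations, so $\cU$ is open.

Suppose that $g_a$ has no non-zero critical value. Then $g_a/g_a'$ is an entire function of finite order. By Lemma \ref{lemma_dominant}, it tends to $1/(i\omega_1)$ as $\im u\to+\infty$ and to $1/(i\omega_N)$ as $\im u\to-\infty$. The Phragm\'en--Lindel\"of principle for a strip shows that it is bounded, and hence constant. This contradicts $\omega_1\ne\omega_N$.

The same two limits and Hadamard's factorization theorem show that $g_a$ has infinitely many zeros. So $f_a$ has a zero $z_0\ne0$. For large $|\lambda|$, the function $f_{\lambda a}=\lambda f_a$ has a fixed point $z_\lambda$, with $z_\lambda\to z_0$ as $\lambda\to\infty$. Its multiplier $z_\lambda f_a'(z_\lambda)/f_a(z_\lambda)$ tends to infinity. Therefore $\dist(0,J(f_{\lambda a}))$ stays bounded, whereas the critical values are multiplied by $\lambda$.
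\end{proof}

For the rest of this section, fix $a^*\in(\dC^*)^N$, and let $B(r):=\{a\in\dC^N:|a-a^*|<r\}$. For a function of $a$ and one further variable, a prime denotes the derivative in the latter, and we sometimes omit $a$.

\begin{lemma}\label{lemma_branches}
There are $r_0>0$, a half-plane $H=\{\re\zeta>\xi\}$ with $\xi\ge2$, and holomorphic maps
$$\ell_0,\ell_1:B(r_0)\times H\to\{\re\zeta>\xi+1\}$$
such that $f_a(\ell_s(a,\zeta))=\zeta$ and
\begin{equation}\label{eq_branches}
|\ell_s(a,\zeta)|\le C\log|\zeta|,\qquad\frac1{C|\zeta|\log|\zeta|}\le|\ell_s'(a,\zeta)|\le\frac12.
\end{equation}
For each $a\in B(r_0)$, the sets $\ell_0(a,H)$ and $\ell_1(a,H)$ are disjoint.
\end{lemma}

\begin{proof}
Choose $r_0$ with $\overline{B(r_0)}\subset(\dC^*)^N$, fix a branch of $\log a_1$ on this ball, and let $\beta:=-\omega_1>0$. By Lemma \ref{lemma_dominant}, there is $Y$ such that
$$h_a(u):=\frac i\beta\Log\frac{g_a(u)e^{i\beta u}}{a_1}$$
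is holomorphic and satisfies $|h_a|\le1$ and $|h_a'|\le1/2$ for $\im u>Y$ and $a\in B(r_0)$. There we have $g_a(u)=a_1\exp(-i\beta(u+h_a(u)))$. So $g_a(u)=\zeta$ holds whenever, for some $k\in\dZ$,
\begin{equation}\label{eq_solve}
u+h_a(u)=u_k,\qquad\text{where }u_k:=\frac i\beta(\Log\zeta-\log a_1)+\frac{2\pi k}\beta.
\end{equation}
Choose $\xi\ge\max\{2,4/\beta\}$ so large that $\im u_k>Y+2$ for $\zeta\in H$. Then $u\mapsto u_k-h_a(u)$ is a contraction of $\overline{D(u_k,1)}$. Its fixed point $L_k(a,\zeta)$ solves \eqref{eq_solve} and is holomorphic in $(a,\zeta)$. Differentiating \eqref{eq_solve} gives
$$\frac2{3\beta|\zeta|}\le|L_k'(a,\zeta)|\le\frac2{\beta|\zeta|}\le\frac12.$$
We have $\re L_k=2\pi k/\beta+O(1)$, uniformly on $B(r_0)\times H$. Fix $k$ such that $\re L_k$ and $\re L_{k+1}$ exceed $(\xi+1)^d$, and put $\ell_s:=L_{k+s}^{1/d}$. Then $\re\ell_s>\xi+1$ by \eqref{eq_root}. The estimates \eqref{eq_branches} follow because $1\le|L_{k+s}|\le C\log|\zeta|$. Finally, $\ell_0(a,\zeta)=\ell_1(a,\tilde\zeta)$ would give $\zeta=\tilde\zeta$ on applying $f_a$, and then $u_k=u_{k+1}$, which is false.
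\end{proof}

For a word $\bw=s_1\dots s_n$ in the letters $0$ and $1$, let $\ell_\bw:=\ell_{s_1}\circ\dots\circ\ell_{s_n}$. If $\xi'$ is large, then both branches map the compact convex set
$$Q:=\{\zeta:\ \re\zeta\ge\xi+1,\ |\zeta|\le\xi'\}$$
into itself. For $\bs=s_1s_2\ldots\in\{0,1\}^\dN$, the limit
$$\chi_a(\bs):=\lim_{n\to\infty}\ell_{s_1\dots s_n}(a,\zeta)\in Q$$
is therefore independent of $\zeta\in Q$, continuous in $\bs$, and holomorphic in $a$. If $\sigma$ denotes the shift, then $f_a\circ\chi_a=\chi_a\circ\sigma$. Let $K_a$ be the image of $\chi_a$. Since $|(f_a^n)'|\ge2^n$ on the compact invariant set $K_a$, we have $K_a\subset J(f_a)$.

\begin{lemma}\label{lemma_coding}
Let $a\in B(r_0)$. If $\bs$ begins with a word $\bw$ of length $n\ge1$, then
\begin{equation}\label{eq_shadow}
|\ell_\bw(a,\zeta)-\chi_a(\bs)|\le C2^{-n}\log|\zeta|\quad\text{for all }\zeta\in H,
\end{equation}
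with $C$ independent of $a$. Moreover, there is $\kappa\in(0,1)$ such that $\chi_a(\bs)$ and $\chi_a(\bs')$ have spherical distance at least $\kappa^n$ whenever $\bs$ and $\bs'$ differ in one of their first $n$ letters. In particular, $\chi_a$ is a homeomorphism onto $K_a$.
\end{lemma}

\begin{proof}
The two points in \eqref{eq_shadow} are the images under $\ell_{s_1\dots s_{n-1}}$ of $\ell_{s_n}(\zeta)$ and of a point of $Q$. As $H$ is convex, \eqref{eq_shadow} follows from \eqref{eq_branches}. If $\bs$ and $\bs'$ first differ in position $m$, then $f_a^{m-1}$ sends one of the corresponding points to $\ell_0(Q)$ and the other to $\ell_1(Q)$. These compact sets are disjoint, $f_a$ is Lipschitz on $Q$, and the spherical and Euclidean metrics are comparable on $Q$. This gives the second claim.
\end{proof}

\section{Critical values}\label{sec_crit}

Products and exponentials of vectors are taken componentwise. If $t\in\dR$ and $\phi\in\dR^N$ satisfy $t\omega\equiv\phi$ modulo $2\pi\dZ^N$, then
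\begin{equation}\label{eq_translate}
g_a(t+u)=g_{ae^{i\phi}}(u).
\end{equation}
We need to know how well a given $\phi$ can be approximated in this way. Estimates of the following kind are well known (see, e.g., \cite{bgw}). We include a short proof.

\begin{lemma}\label{lemma_kronecker}
If $R$ is sufficiently large, then for every $\phi\in\dR^N$ there is $t\in[R,2R]$ with
$$\dist(t\omega-\phi,\,2\pi\dZ^N)\le R^{-1/N}.$$
\end{lemma}

\begin{proof}
Let $\delta:=R^{-1/N}$. Take smooth non-negative functions $\rho$ and $\gamma$ with integral $1$, supported in the unit ball of $\dR^N$ and in $[1,2]$, respectively. By the Poisson summation formula,
$$P(x):=\Big(\frac{2\pi}\delta\Big)^N\sum_{n\in\dZ^N}\rho\Big(\frac{x-2\pi n}\delta\Big)=\sum_{n\in\dZ^N}\hat\rho(\delta n)e^{in\cdot x},$$
where $\hat\rho(y)=\int\rho(x)e^{-ix\cdot y}dx$. Both $\hat\rho$ and $\hat\gamma$ decay faster than any power. Hence \eqref{eq_dioph} gives, for every $p\in\dN$,
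\begin{align*}
\left|\int P(Rs\omega-\phi)\gamma(s)\,ds-1\right|&\le\sum_{n\ne0}|\hat\rho(\delta n)|\,|\hat\gamma(-Rn\cdot\omega)|\\
&\le C_pR^{-p}\sum_{n\ne0}|\hat\rho(\delta n)|\,|n|^{\tau p}\le C_p'R^{-p}\delta^{-N-\tau p}.
\end{align*}
The last expression equals $C_p'R^{1-p(1-\tau/N)}$. For a suitable $p$, it tends to $0$ as $R\to\infty$. So $P(t\omega-\phi)>0$ for some $t\in[R,2R]$.
\end{proof}

Next we study the critical values of the functions $g_{ae^{i\phi}}$. The set
$$T(a):=\{ae^{i\phi-y\omega}:\ \phi\in\dR^N,\ y\in\dR\}$$
is a real submanifold of $(\dC^*)^N$ of dimension $N+1$. We call $b\in T(a)$ \textit{good} if
$$\sum_k\omega_kb_k=0,\qquad\sum_k\omega_k^2b_k\ne0,\qquad b_1/b_2\notin\dR,$$
and we call $\sum_kb_k$ the \textit{value} of $b$. For $b=ae^{i\phi-y\omega}$, the first two conditions say that $iy$ is a simple critical point of $g_{ae^{i\phi}}$. The corresponding critical value is the value of $b$. Put
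$$M:=N-3.$$

\begin{lemma}\label{lemma_good}
Let $b\in T(a)$ be good, with value $x$. Then every complex number sufficiently close to $x$ is the value of a good point of $T(a)$. Moreover, for every $p\in\dC^N$ there are good points $b^1,\dots,b^M\in T(a)$, all with value $x$, such that $b^1-p,\dots,b^M-p$ are linearly independent over $\dC$.
\end{lemma}

\begin{proof}
Define a complex linear map $\Pi:\dC^N\to\dC^2$ by $\Pi(w):=(\sum_kw_k,\sum_k\omega_kw_k)$. The tangent space of $T(a)$ at $b$ is $X:=b\,(i\dR^N+\dR\omega)$, and $X\cap iX=\dC\,b\omega$. Since $b$ is good, $\Pi$ maps $\dC\,b\omega$ bijectively onto $\{0\}\times\dC$. The first coordinates of the vectors in $\Pi(X)$ include $ib_1$ and $ib_2$, which span $\dC$ over $\dR$. Thus $\Pi(X)=\dC^2$, that is, the restriction of $\Pi$ to $T(a)$ is a submersion at $b$. This proves the first claim.

It also shows that, near $b$, the good points with value $x$ form a real manifold $F$ of dimension $N+1-4=M$, with tangent space $Z:=X\cap\ker\Pi$ at $b$. We have
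$$Z\cap iZ=\dC\,b\omega\cap\ker\Pi=\{0\},$$
so the complex span of $Z$ has dimension $M$. The complex span of $F-p$ contains all differences of points of $F$, and hence contains $Z$. Its dimension is therefore at least $M$.
\end{proof}

The following lemma provides the parameters at which the construction starts. For each $a^*$, we fix a choice of the objects in Lemma \ref{lemma_branches}.

\begin{lemma}\label{lemma_start}
For every $a^*$ in a dense subset of $\cU$, there are $\nu\ge0$ and a good point of $T(a^*)$ whose value $x^*$ satisfies
$$f_{a^*}^\nu(x^*)\in K_{a^*}\quad\text{and}\quad(f_{a^*}^\nu)'(x^*)\ne0.$$
\end{lemma}

\begin{proof}
Let $a\in\cU$. There are a critical point $c$ of $g_a$ and a repelling periodic point $z_0$ of $f_a$ with $|z_0|<|g_a(c)|$. The vector $ae^{ic\omega}$ lies in the hyperplane $\sum_k\omega_kb_k=0$. On this hyperplane, $\sum_k\omega_k^2b_k$ does not vanish identically, and $b_1/b_2$ is not constant. So there are parameters $a^*$ arbitrarily close to $a$ for which $b:=a^*e^{ic\omega}\in T(a^*)$ is good. As $z_0$ persists, we may assume that the value $x$ of $b$ satisfies $|x|>\dist(0,J(f_{a^*}))$.

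For real $t$, the point $e^{it}b\in T(a^*)$ is good and has the value $e^{it}x$. By Lemma \ref{lemma_dominant}, one of these values lies in $J(f_{a^*})$. By Lemma \ref{lemma_good}, the values of good points thus cover an open set $V$ which meets $J(f_{a^*})$. Montel's theorem shows that $\bigcup_nf_{a^*}^n(V)$ omits at most one point of $\dC$. Since $K_{a^*}$ is uncountable, this union contains a point of $K_{a^*}$ which is not on the forward orbit of a critical point. Let $x^*\in V$ be an iterated preimage of that point.
\end{proof}

\section{Proof of Theorem \ref{thm_detailed}}\label{sec_proof}

Two more lemmas are needed. The first one will be used to correct the parameter.

\begin{lemma}\label{lemma_correct}
Let $\Lambda_1,\dots,\Lambda_M$ be linearly independent linear forms on $\dC^N$. There are $\eta,C_0>0$ with the following property. Let $a'\in\dC^N$, $\delta>0$ and $I\subset\{1,\dots,M\}$. For $m\in I$, let $E_m$ be holomorphic near the ball $\{|a-a'|\le C_0\delta\}$, and suppose that $|E_m(a')|\le\delta$ and that $\|dE_m-\Lambda_m\|\le\eta$ on the ball. Then the functions $E_m$ have a common zero in the ball.
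\end{lemma}

\begin{proof}
Put $E_m(a):=\Lambda_m(a-a')$ for $m\notin I$, and let $E:=(E_1,\dots,E_M)$. Equip $\dC^M$ with the maximum norm, and let $S$ be a right inverse of $(\Lambda_1,\dots,\Lambda_M)$. Take $C_0:=2\|S\|$ and $\eta:=1/C_0$. Then $w\mapsto w-E(a'+Sw)$ is $\frac12$-Lipschitz on $\{\|w\|\le2\delta\}$ and maps this set into itself. So it has a fixed point.
\end{proof}

The second one is a crude version of an estimate of Berger and Bochi \cite{berger-bochi}.

\begin{lemma}\label{lemma_count}
Let $a$ and $\kappa$ be as in Lemma \ref{lemma_coding}. For large $n$, there are at least $\exp(2^n/(16n))$ invariant probability measures on $K_a$ whose mutual Wasserstein distances are at least $\kappa^n/8$.
\end{lemma}

\begin{proof}
Let $\pi_0,\dots,\pi_P$ be the uniform measures on the cycles in $K_a$ whose period divides $n$. Then $P\ge2^n/(2n)$, and the points of these cycles have mutual distances at least $\kappa^n$. For $I\subset\{1,\dots,P\}$, put
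$$\pi_I:=\frac1P\sum_{l\in I}\pi_l+\Big(1-\frac{|I|}P\Big)\pi_0.$$
Given $I$ and $I'$, there is a $1$-Lipschitz function which equals $\kappa^n/2$ on the cycles with index in $I\setminus I'$, equals $-\kappa^n/2$ on those with index in $I'\setminus I$, and vanishes on the remaining ones. Hence
$$d_W(\pi_I,\pi_{I'})\ge\frac{\kappa^n}2\cdot\frac{|I\triangle I'|}P.$$
By Hoeffding's inequality, for each $I$ there are at most $e^{-P/8}2^P$ sets $I'$ with $|I\triangle I'|<P/4$. A maximal family of sets with pairwise symmetric differences of size at least $P/4$ thus has at least $e^{P/8}$ members.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_detailed}]
Let $a^*$, $x^*$ and $\nu$ be as in Lemma \ref{lemma_start}. We construct a parameter with the required properties arbitrarily close to $a^*$.

\medskip\noindent\textit{Choice of the constants.}
Write $f_{a^*}^\nu(x^*)=\chi_{a^*}(\bs^*)$. After decreasing $r_0$, the implicit function theorem gives a disk $\Delta$ centred at this point and a holomorphic function $\psi$ on $B(r_0)\times\Delta$ with
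$$f_a^\nu(\psi(a,\zeta))=\zeta\quad\text{and}\quad\psi(a^*,\chi_{a^*}(\bs^*))=x^*.$$
We may assume that $|\psi'|$ lies between two positive constants, and that $\chi_a(\bs^*)$ stays in a compact subset of $\Delta$. Let $x(a):=\psi(a,\chi_a(\bs^*))$.

Apply Lemma \ref{lemma_good} with $p_k:=a_k^*\,(\partial x/\partial a_k)(a^*)$. We obtain good points
$$b^m=a^*e^{i\phi^m-y_m\omega},\qquad1\le m\le M,$$
with value $x^*$. For $(a,\phi)$ near $(a^*,\phi^m)$, the function $g_{ae^{i\phi}}$ has a simple critical point $c^m(a,\phi)$ near $iy_m$. This point and its critical value $v^m(a,\phi)$ are holomorphic in $(a,\phi)$. At $(a^*,\phi^m)$ we have
\begin{equation}\label{eq_partials}
v^m=x^*,\qquad\frac{\partial v^m}{\partial a_k}=\frac{b_k^m}{a_k^*},\qquad\frac{\partial v^m}{\partial\phi_k}=ib_k^m.
\end{equation}
Thus the linear forms
$$\Lambda_m:=d_av^m(a^*,\phi^m)-dx(a^*)$$
have the coefficients $(b^m_k-p_k)/a^*_k$, and so they are linearly independent. Let $\eta$ and $C_0$ be given by Lemma \ref{lemma_correct}.

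Choose $r_1\in(0,r_0/2)$ such that, for every $m$ and for $|a-a^*|<2r_1$ and $|\phi-\phi^m|<2r_1$, the functions $c^m$ and $v^m$ and their first derivatives are bounded, and
\begin{equation}\label{eq_dv}
\|d_av^m(a,\phi)-dx(a)-\Lambda_m\|\le\eta/2.
\end{equation}
Since $b_1^m/b_2^m\notin\dR$, the real implicit function theorem and \eqref{eq_partials} yield $r_2\in(0,r_1)$ with the following property:
\begin{equation}\label{eq_onto}
\begin{gathered}
\text{if }|a-a^*|<r_2\text{ and }|w-x^*|<r_2,\text{ then for each }m\\
\text{there is }\phi\in\dR^N\text{ with }|\phi-\phi^m|<r_1\text{ and }v^m(a,\phi)=w.
\end{gathered}
\end{equation}
Choose a positive $r<\min\{r_2,r_0/300\}$ such that $|x(a)-x^*|<r_2/2$ on $B(r)$.

Let $Q':=\{\zeta:\dist(\zeta,Q)<1\}\subset H$. By \eqref{eq_shadow}, we can fix $q$ so large that
$$\Psi(a,\zeta):=\psi\big(a,\ell_{s_1^*\dots s_q^*}(a,\zeta)\big)$$
is defined on $B(r_0)\times Q'$ and satisfies
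\begin{equation}\label{eq_Psi}
|\Psi(a,\zeta)-x(a)|<\min\{r_2/2,\ \eta r/2\}.
\end{equation}
On this set, $|\Psi'|$ lies between two positive constants. With $n_*:=\nu+q$, we have $f_a^{n_*}(\Psi(a,\zeta))=\zeta$.

Finally, let $R_1$ be large, and put
$$R_{j+1}:=R_j^{7/4}\quad\text{and}\quad W_j:=D\big(\tfrac32R_j,\,R_j\big).$$
The constants below do not depend on $j$ or $R_1$. Neither they nor the required size of $R_1$ depend on the words that we choose next.

\medskip\noindent\textit{Choice of the words.}
For a word $\bw$ of length $n$ and $\re u>\xi^d$, let
$$\Theta_\bw(a,u):=\ell_\bw(a,u^{1/d}).$$
This function is injective in $u$, because $(f_a^n(\Theta_\bw(a,u)))^d=u$.

Suppose that to each $j$ we have assigned a periodic sequence of letters which is infinite to the left. Let $\bw_j$ be the shortest non-empty final segment of this sequence with
$$|\Theta_{\bw_j}'(a^*,R_{j+1})|\le R_j^{-1.94},$$
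and let $n_j$ be its length. By \eqref{eq_branches}, for a single letter this derivative has modulus at least
$$\frac1{CR_{j+1}\log R_{j+1}}>R_j^{-1.8}.$$
Each further branch is applied at a point of modulus at most $C\log R_{j+1}$. It therefore multiplies the modulus of the derivative by a factor between $(\log R_j)^{-2}$ and $1/2$. It follows that $\bw_j$ exists, and that
\begin{equation}\label{eq_length}
|\Theta_{\bw_j}'(a^*,R_{j+1})|\ge\frac{R_j^{-1.94}}{(\log R_j)^2}\quad\text{and}\quad n_j\ge\frac{0.07\log R_j}{\log\log R_j}\ge\sqrt{\log R_j}.
\end{equation}
By \eqref{eq_shadow} and \eqref{eq_length}, $\Theta_{\bw_j}$ maps $B(r_0)\times W_{j+1}$ into $Q'$. So we can define
$$\Phi_j(a,u):=\Psi(a,\Theta_{\bw_j}(a,u))\quad\text{for }(a,u)\in B(r_0)\times W_{j+1}.$$
This function is also injective in $u$.

The function $a\mapsto-\log|\Theta_{\bw_j}'(a,R_{j+1})|$ is positive and pluriharmonic on $B(r_0)$. By Harnack's inequality on complex lines through $a^*$, its values on $B(r)$ lie between $0.99$ and $1.01$ times its value at $a^*$. Moreover, $\Theta_{\bw_j}(a,\cdot)$ is injective on $D(\frac32R_{j+1},\frac54R_{j+1})$, so by Koebe's theorem its distortion on $W_{j+1}$ is bounded by an absolute constant. Together with the bounds for $\Psi'$, this gives
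\begin{equation}\label{eq_Phi}
R_j^{-1.98}\le|\Phi_j'(a,u)|\le R_j^{-1.9}\quad\text{on }B(r)\times W_{j+1}.
\end{equation}

We now specify the periodic sequences. Let $\bs:=\bw_1\bw_2\bw_3\dots$, and let $\varpi_j$ be the empirical measure of the first $n_1+\dots+n_j$ points of the orbit of $\bs$ under $\sigma$. List the periodic orbits of $\sigma$ in such a way that each appears infinitely often. We assign the $l$-th orbit of the list to all $j$ in a block $j_{l-1}<j\le j_l$, where $j_0=0$. Since $n_j\to\infty$, we can take $j_l$ so large that $\varpi_{j_l}$ is within $1/l$ of the uniform measure on this orbit, whatever the later words are. Here we use any fixed metric for the weak topology. Periodic measures are dense among the invariant probability measures of the shift \cite{sigmund}. Hence
\begin{equation}\label{eq_symbolic}
\text{every $\sigma$-invariant probability measure is a limit point of }(\varpi_j).
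\end{equation}

\medskip\noindent\textit{Choice of the critical points and of the parameter.}
Let $m(j)\in\{1,\dots,M\}$ be congruent to $j$ modulo $M$. We will choose $t_j\in[R_j,2R_j]$ and $\phi^{(j)}\in\dR^N$ with
$$\phi^{(j)}\equiv t_j\omega\pmod{2\pi\dZ^N}\quad\text{and}\quad|\phi^{(j)}-\phi^{m(j)}|<2r_1.$$
By \eqref{eq_translate}, for $a\in B(2r)$ the point
$$c_j(a):=t_j+c^{m(j)}(a,\phi^{(j)})$$
is then a critical point of $g_a$, with critical value $v_j(a):=v^{m(j)}(a,\phi^{(j)})$. We have $D(c_j(a),1)\subset W_j$ and $|\im c_j(a)|\le C$. Define
$$E_j(a):=v_j(a)-\Phi_j(a,c_{j+1}(a))\quad\text{and}\quad\tilde E_j(a):=v_j(a)-\Phi_j(a,R_{j+1}).$$
Our aim is to make all $E_j$ very small. The function $\tilde E_j$ stands in for $E_j$ as long as $c_{j+1}$ has not been chosen.

By \eqref{eq_Psi}, each of the two subtracted terms differs from $x(a)$ by at most $\eta r/2$ on $B(2r)$. Cauchy's estimate and \eqref{eq_dv} thus show that, for any admissible choices,
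\begin{equation}\label{eq_dE}
\|dE_j-\Lambda_{m(j)}\|\le\eta\quad\text{and}\quad\|d\tilde E_j-\Lambda_{m(j)}\|\le\eta\quad\text{on }B(r).
\end{equation}

Let $a^{(0)}:=a^*$. By induction on $j\ge1$, we choose $t_j$, $\phi^{(j)}$ and a parameter $a^{(j)}$ such that
\begin{equation}\label{eq_exact}
\tilde E_j(a^{(j)})=0,\qquad E_l(a^{(j)})=0\quad\text{for }\max\{1,j-M+1\}\le l\le j-1,
\end{equation}
and
\begin{equation}\label{eq_step}
|a^{(j)}-a^{(j-1)}|\le C_0C_1R_j^{-1/N}.
\end{equation}
Here $C_1\ge2$ is a bound for the norms of the derivatives of the functions $v^m$ with respect to $\phi$. We take $R_1$ so large that $C_0C_1\sum_jR_j^{-1/N}<r/2$. Then all parameters and balls that occur in the induction lie in $B(r/2)$.

Suppose that $a':=a^{(j-1)}$ has been found. By \eqref{eq_Psi}, we have $|\Phi_j(a',R_{j+1})-x^*|<r_2$. So \eqref{eq_onto} provides a real vector $\phi$ with $|\phi-\phi^{m(j)}|<r_1$ and
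$$v^{m(j)}(a',\phi)=\Phi_j(a',R_{j+1}).$$
Lemma \ref{lemma_kronecker} gives admissible $t_j$ and $\phi^{(j)}$ with $|\phi^{(j)}-\phi|\le R_j^{-1/N}<r_1$. Therefore
$$|\tilde E_j(a')|\le C_1R_j^{-1/N}.$$
If $j\ge2$, then $E_{j-1}$ is now defined. Since $\tilde E_{j-1}(a')=0$, we deduce from \eqref{eq_Phi} that
\begin{align*}
|E_{j-1}(a')|&=|\Phi_{j-1}(a',R_j)-\Phi_{j-1}(a',c_j(a'))|\\
&\le2R_jR_{j-1}^{-1.9}=2R_j^{-3/35}\le C_1R_j^{-1/N}.
\end{align*}
The other functions in \eqref{eq_exact} vanish at $a'$ by the induction hypothesis. The indices occurring in \eqref{eq_exact} are distinct modulo $M$. In view of \eqref{eq_dE}, Lemma \ref{lemma_correct} applies with $\delta=C_1R_j^{-1/N}$ and yields $a^{(j)}$. This completes the induction.

By \eqref{eq_step}, the parameters $a^{(j)}$ converge to some $a\in B(r)$, and
$$|a-a^{(j-1)}|\le CR_j^{-1/N}\quad\text{for all }j\ge1.$$
In particular, $a$ is as close to $a^*$ as we wish if $R_1$ is large, and so we may assume that $a\in\cU$. By \eqref{eq_exact}, we have $E_j(a^{(j+M-1)})=0$. Thus \eqref{eq_dE} gives
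\begin{equation}\label{eq_small}
|E_j(a)|\le CR_{j+M}^{-1/N}=CR_j^{-(7/4)^{N-3}/N}\le CR_j^{-16}.
\end{equation}
For the last inequality, note that $(7/4)^{10}>269>16\cdot13$, and that $(7/4)^{N-3}/N$ increases with $N$. From now on $a$ is this parameter, and we write $f:=f_a$.

\medskip\noindent\textit{The wandering domain.}
Put
$$\Delta_j:=D(c_j,R_j^{-8})\quad\text{and}\quad D_j:=\{u^{1/d}:u\in\Delta_j\}.$$
The disks $\Delta_j$ lie in a fixed horizontal strip, on which $g_a''$ is bounded. As $g_a'(c_j)=0$, Taylor's formula and \eqref{eq_small} show that
\begin{equation}\label{eq_squeeze}
f(D_j)=g_a(\Delta_j)\subset D\big(\Phi_j(c_{j+1}),\,CR_j^{-16}\big).
\end{equation}
On the other hand, $\Delta_{j+1}$ has radius $R_j^{-14}$. By \eqref{eq_Phi} and Koebe's one-quarter theorem,
$$\Psi(\ell_{\bw_j}(D_{j+1}))=\Phi_j(\Delta_{j+1})\supset D\big(\Phi_j(c_{j+1}),\,\tfrac14R_j^{-15.98}\big).$$
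For large $R_1$, it follows that
\begin{equation}\label{eq_nested}
f^{1+n_*}(D_j)\subset\ell_{\bw_j}(D_{j+1})\quad\text{and}\quad f^{1+n_*+n_j}(D_j)\subset D_{j+1}\quad\text{for all }j\ge1.
\end{equation}

The sets $f(D_j)$ lie in a fixed bounded set. By \eqref{eq_squeeze}, the sets $f^n(D_j)$ with $1\le n\le n_*$ thus have diameter at most $CR_j^{-16}$. Since the branches $\ell_s$ are contractions, the sets $f^n(D_j)$ with $1+n_*\le n\le1+n_*+n_j$ have diameter at most $\diam D_{j+1}\le2R_{j+1}^{-8}$. Hence $\diam f^n(D_1)\to0$ as $n\to\infty$.

Consequently, $D_1$ lies in a component $U$ of $F(f)$. All limit functions of $(f^n)$ on $U$ are constant, by the identity theorem. So the spherical distance of $f^n(z)$ and $f^n(z')$ tends to zero for all $z,z'\in U$. The sets $D_j$ tend to infinity, whereas the sets $f(D_j)$ stay bounded. Thus every orbit in $U$ is unbounded and has a bounded subsequence. By the classification of periodic Fatou components (see \cite{bergweiler}), an orbit in an eventually periodic component of an entire function is bounded or tends to infinity. Therefore $U$ is an oscillating wandering domain.

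\medskip\noindent\textit{Empirical measures and emergence.}
Let $K:=K_a$. Then (a) holds by Lemma \ref{lemma_coding}. Let $z\in D_1$, and put
$$T_j:=\sum_{l=1}^j(1+n_*+n_l).$$
By \eqref{eq_nested}, the point $z_{j+1}:=f^{T_j}(z)$ lies in $D_{j+1}$. The $n_j$ points of the orbit just before it are the points $\ell_\bw(z_{j+1})$, where $\bw$ runs through the non-empty final segments of $\bw_j$. If $\bw$ has length $n$, then \eqref{eq_shadow} gives
$$\big|\ell_\bw(z_{j+1})-\chi_a(\sigma^{n_1+\dots+n_j-n}\bs)\big|\le C2^{-n}\log R_j.$$
The sum of the corresponding spherical distances is at most
$$C\sum_{n\ge1}\min\{1,\,2^{-n}\log R_j\}\le C\log\log R_j,$$
and this is $o(n_j)$ by \eqref{eq_length}. The number $1+n_*$ of the other points of the $j$-th excursion is also $o(n_j)$. It follows that
$$d_W\big(\mu_{T_j}^z,\,(\chi_a)_*\varpi_j\big)\to0\quad\text{as }j\to\infty.$$
As all orbits in $U$ are asymptotic to each other, this holds for every $z\in U$. In view of \eqref{eq_symbolic}, for each invariant probability measure $\mu$ on $K$ there is a sequence of times $n$ along which $\mu_n^z\to\mu$ for all $z\in U$. This proves (b).

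Now suppose that $\mu_1,\dots,\mu_L$ satisfy \eqref{eq_emergence}. Restricting the integral to $U$ and passing to the limit along such a sequence of times, we obtain
$$\area(U)\cdot\min_{1\le l\le L}d_W(\mu,\mu_l)<\varepsilon$$
for every invariant probability measure $\mu$ on $K$. Let $\varepsilon$ be small, and let $n$ be the largest integer with $\varepsilon\le\area(U)\kappa^n/16$. Then each measure from Lemma \ref{lemma_count} has distance less than $\kappa^n/16$ from some $\mu_l$, and no $\mu_l$ can serve two of them. Hence
$$\cE_f(\varepsilon)\ge\exp\Big(\frac{2^n}{16n}\Big).$$
Since $n\sim\log(1/\varepsilon)/\log(1/\kappa)$, part (c) follows for every positive $\alpha<\log2/\log(1/\kappa)$.
\end{proof}

\begin{remark}
The number of terms enters in \eqref{eq_small}. Each additional frequency weakens the exponent $1/N$ in Lemma \ref{lemma_kronecker} only slightly, but it allows each condition to be kept exact for one more step. That step multiplies the exponent by $7/4$.
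\end{remark}

\section{Verification of Example \ref{example}}\label{sec_example}

The frequencies $1,\theta,\dots,\theta^{12}$ are real, and both signs occur. The number $\theta=-2^{1/13}$ is a root of $X^{13}+2$, which is irreducible by Eisenstein's criterion. So for $n=(n_0,\dots,n_{12})\in\dZ^{13}\setminus\{0\}$, the number $\sum_kn_k\theta^k$ is a non-zero algebraic integer. Its images under the twelve other embeddings of $\mathbb{Q}(\theta)$ into $\dC$ have modulus at most $C|n|$, and its norm has modulus at least $1$. Hence
$$\Big|\sum_{k=0}^{12}n_k\theta^k\Big|\ge(C|n|)^{-12}.$$
After the frequencies are put in increasing order, our assumptions hold with $N=13$, $\tau=12$ and $d=1$.

If $f(0)=0$ and $|f'(0)|>1$, then $0$ is a repelling fixed point, so $\dist(0,J(f))=0$. By Lemma \ref{lemma_U}, the function $f$ has a non-zero critical value. Its coefficient vector therefore lies in $\cU$, and the claim follows from Theorem \ref{thm_short} and Lemma \ref{lemma_dominant}.

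\begin{thebibliography}{99}

\bibitem{baker} I. N. Baker, An entire function which has wandering domains, \textit{J. Austral. Math. Soc. Ser. A} 22 (1976), 173--176.

\bibitem{berger} P. Berger, Emergence and non-typicality of the finiteness of the attractors in many topologies, \textit{Proc. Steklov Inst. Math.} 297 (2017), 1--27.

\bibitem{berger-biebler} P. Berger and S. Biebler, Emergence of wandering stable components, \textit{J. Amer. Math. Soc.} 36 (2023), 397--482; arXiv:2001.08649.

\bibitem{berger-bochi} P. Berger and J. Bochi, On emergence and complexity of ergodic decompositions, \textit{Adv. Math.} 390 (2021), 107904.

\bibitem{bergweiler} W. Bergweiler, Iteration of meromorphic functions, \textit{Bull. Amer. Math. Soc. (N.S.)} 29 (1993), 151--188.

\bibitem{bishop} C. J. Bishop, Constructing entire functions by quasiconformal folding, \textit{Acta Math.} 214 (2015), 1--60.

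\bibitem{bgw} J. Bourgain, F. Golse and B. Wennberg, On the distribution of free path lengths for the periodic Lorentz gas, \textit{Comm. Math. Phys.} 190 (1998), 491--508.

\bibitem{colli-vargas} E. Colli and E. Vargas, Non-trivial wandering domains and homoclinic bifurcations, \textit{Ergodic Theory Dynam. Systems} 21 (2001), 1657--1681.

\bibitem{el87} A. E. Eremenko and M. Yu. Lyubich, Examples of entire functions with pathological dynamics, \textit{J. London Math. Soc. (2)} 36 (1987), 458--468.

\bibitem{el92} A. E. Eremenko and M. Yu. Lyubich, Dynamical properties of some classes of entire functions, \textit{Ann. Inst. Fourier (Grenoble)} 42 (1992), 989--1020.

\bibitem{fjl} N. Fagella, X. Jarque and K. Lazebnik, Univalent wandering domains in the Eremenko--Lyubich class, \textit{J. Anal. Math.} 139 (2019), 369--395.

\bibitem{goldberg-keen} L. R. Goldberg and L. Keen, A finiteness theorem for a dynamical class of entire functions, \textit{Ergodic Theory Dynam. Systems} 6 (1986), 183--192.

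\bibitem{mps} D. Mart\'i-Pete and M. Shishikura, Wandering domains for entire functions of finite order in the Eremenko--Lyubich class, \textit{Proc. Lond. Math. Soc. (3)} 120 (2020), 155--191.

\bibitem{mbrg} H. Mihaljevi\'c-Brandt and L. Rempe-Gillen, Absence of wandering domains for some real entire functions with bounded singular sets, \textit{Math. Ann.} 357 (2013), 1577--1604.

\bibitem{sigmund} K. Sigmund, On dynamical systems with the specification property, \textit{Trans. Amer. Math. Soc.} 190 (1974), 285--299.

\bibitem{sullivan} D. Sullivan, Quasiconformal homeomorphisms and dynamics I. Solution of the Fatou--Julia problem on wandering domains, \textit{Ann. of Math. (2)} 122 (1985), 401--418.

\bibitem{wolff} M. Wolff, Exponential polynomials with Fatou and non-escaping sets of finite Lebesgue measure, arXiv:1908.03037 (2019).

\end{thebibliography}

\end{document}
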